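\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}

\title{Noether's problem for $p$-groups\\ and the size of centralizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a group-theoretic necessary condition for a positive answer to Noether's problem. Let $G$ be a $p$-group of class two with center $Z$, and let $K$ be a field of characteristic zero. If $K(G)$ is rational, or only retract rational, then $G$ has an abelian subgroup $A\supsetneq Z$ with $|A:Z|\,|C_G(A):Z|\ge |G:Z|^{(p-2)/(p-1)}$. A sharper form of the condition shows that, for each $p\ge 41$, almost all groups of class two and exponent $p$ with commutator subgroup of order $p^3$ are counterexamples, although their unramified Brauer groups vanish. There is a similar condition in every class $c<p$, and it rules out the free nilpotent groups of exponent $p$ on sufficiently many generators. The proof measures the $p$-adic size of logarithmic differentials.
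\end{abstract}

\section{Introduction}

For a finite group $G$ and a field $K$, write $K(G)$ for the field of invariants of $G$ acting on $K(x_g:g\in G)$ through the regular representation. Noether's problem is to decide when $K(G)$ is rational over $K$. Rational fields are stably rational, and stably rational fields are retract rational. For infinite $K$, retract rationality of $K(G)$ amounts to the existence of a generic polynomial for $G$ over $K$ \cite[Chapter 5]{JLY}.

For a $p$-group the answer is positive in characteristic $p$ \cite{Ku}. In characteristic zero, the positive results concern groups of small order or of special structure. Here is a typical one.

\begin{theorem}[Chu and Kang \cite{CK}; Kang \cite{Ka}]
Let $G$ be a $p$-group which has order at most $p^4$ or has a cyclic subgroup of index $p^2$. Then $\C(G)$ is rational.
\end{theorem}

The negative results come from unramified cohomology of degree two or three.

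\begin{theorem}[Saltman \cite{Sa}; Bogomolov \cite{Bo}; Peyre \cite{Pe}]
For every $p$ there are $p$-groups $G$ such that the unramified Brauer group $B_0(G)$ of $\C(G)$ is non-zero. For odd $p$ there are $p$-groups with $B_0(G)=0$ and $H^3_{\rm nr}(\C(G),\mathbb Q/\Z)\neq0$. In both cases $\C(G)$ is not retract rational.
\end{theorem}

Smaller groups of these two kinds are found in \cite{HKK,HKY}. The work closest to ours is a recent theorem on group schemes in characteristic $p$.

\begin{theorem}[Erol and Valloni \cite{EV}]\label{tEV}
Over an algebraically closed field of characteristic $p\ge5$, there is a central extension of $\alpha_p^3$ by $\mu_p^3$ whose generically free linear quotients are not separably unirational.
\end{theorem}

One would like to know what rationality of $K(G)$ says about the subgroups of $G$. Our main result is an answer for groups of class two.

\begin{theorem}\label{tA}
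Let $G$ be a $p$-group of nilpotency class two with center $Z$. Suppose that $K(G)$ is retract rational over $K$ for some field $K$ of characteristic zero. Then $G$ has an abelian subgroup $A\supsetneq Z$ such that
\[
|A:Z|\cdot|C_G(A):Z|\ \ge\ |G:Z|^{(p-2)/(p-1)}.
\]
If $|G:Z|<p^p$, then $A$ can be chosen with $|A|\,|C_G(A)|\ge|G|\,|Z|$.
\end{theorem}

The non-abelian groups of order $p^3$ show that no exponent larger than $1$ is possible. We deduce Theorem \ref{tA} from a finer statement. When $V=G/Z$ is elementary abelian, the commutator is an alternating $\F_p$-bilinear map $V\times V\to[G,G]$. Extend it to $\overline V=V\otimes\Fb_p$. For a subspace $U\subset\overline V$, let $U^\perp$ be the space of vectors commuting with $U$, and call $U$ \emph{isotropic} if $U\subset U^\perp$.

\begin{theorem}\label{tB}
In Theorem \ref{tA}, assume that $p$ is odd and $V=G/Z$ is elementary abelian. Then there is an isotropic subspace $U\subset\overline V$, containing a non-zero vector of $V$, such that
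\[
\codim U^\perp\le\frac p{p-2}\,\dim U.
\]
\end{theorem}

So Noether's problem has a negative answer whenever the commutator map is a sufficiently good expander. This happens already for very small commutator subgroups. For odd $p$ and a linear map $b:\bigwedge^2\F_p^d\to\F_p^r$, let $G_b$ be the set $\F_p^d\times\F_p^r$ with the product $(x,z)(x',z')=(x+x',z+z'+\frac12b(x,x'))$. It is a group of exponent $p$ with commutator map $b$.

\begin{theorem}\label{tC}
Fix $p\ge5$ and $r$ with $(p/3)^r>p^{2p/(p-2)}$; for instance $p\ge41$ and $r\ge3$, or $p\ge5$ and $r\ge11$. For a proportion of the maps $b$ which tends to $1$ as $d\to\infty$, we have $B_0(G_b)=0$, while $K(G_b)$ is not retract rational for any field $K$ of characteristic zero.
\end{theorem}

The method also applies in higher class, and it constrains the degrees of unirational parametrizations.

\begin{theorem}\label{tD}
Let $G$ be a finite group and $\varphi:G\to\F_p^d$ a homomorphism, $d\ge1$. Let $2\le c<p$, and suppose that some subgroup of exponent $p$ and class at most $c$ maps onto $\F_p^d$. Put
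\[
\delta=\frac{d(p-c)}{c(p-1)}-\max_{\varphi(g)\ne0}\dim\varphi(C_G(g)).
\]
If $\delta>0$ and $\operatorname{char}K=0$, then $K(G)$ is not retract rational over $K$. Moreover every finite extension of $K(G)$ which is rational over $K$ has degree divisible by $p^{\lceil\delta\rceil}$.
\end{theorem}

\begin{cor}\label{cE}
Let $2\le c<p$, and let $G$ be the free group of exponent $p$ and class $c$ on $d$ generators. If $d>c(p-1)/(p-c)$, then $G$ has no generic polynomial in characteristic zero.
\end{cor}

We attach a real number $\ell$ to a $G$-extension of a $p$-adic field with imperfect residue field. It records how far the logarithmic differentials of the associated Kummer classes are from being divisible by $p$. The proof has three parts: (a) Weil reciprocity bounds $\ell$ on a rational family by its values at the branch points; (b) the commutator relations bound $\ell$ at a branch point; (c) an action of the group which is $p$-adically close to the identity gives an extension with larger $\ell$.

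Theorem \ref{tEV} is proved with an unramified differential form, and the quotients $\C(G)$ have no such forms. Still, the two arguments are related. The inequality $p(d-2)>2(d-1)$ of \cite{EV} is that of Corollary \ref{cE} for $c=2$, and our Lemma \ref{lK2} is a counterpart in mixed characteristic of \cite[Lemma 3.1]{EV}. Detecting $p$-primary classes by differential forms after reduction is an idea of Bloch and Kato \cite{BK} and of Bloch and Esnault \cite{BE}; see \cite{AV} for a different use of reduction in Noether's problem. The use of residues and centralizers follows \cite{Bo,CTO,Pe}.

Our conditions are only necessary ones. They say nothing about $2$-groups or about extraspecial groups, and we do not compute the higher unramified cohomology of our examples.

Section 2 lists the results we quote. In Section 3 we define $\ell$, and Sections 4, 5 and 6 carry out (a), (b) and (c). The theorems are proved in Sections 7 and 8.

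\medskip\noindent{\bf Standing Notations.}
From Section 2 to Section 6, $p$ is odd. The absolute Galois group of a field $F$ is $\Gamma_F$, and $K_q(F)$ is its Milnor $K$-group. The ring of integers of a valued field $F$ is $O_F$, a bar denotes reduction to the residue field, and the valuation $v$ is normalized by $v(p)=1$. A variety $X$ is retract rational if the identity of a dense open subset of $X$ factors through an open subset of an affine space.

\section{Preliminaries}

\begin{theorem}[Epp \cite{Ep}]\label{tEpp}
Let $E\subset L$ be an extension of complete discretely valued fields of characteristic zero. Suppose that the residue field of $E$ is $\Fb_p$ and that of $L$ is finitely generated over it. Then there is a finite extension $E'/E$ such that a uniformizer of $E'$ is a uniformizer of every factor of $L\otimes_EE'$.
\end{theorem}

\begin{theorem}[see {\cite[Chapters 7 and 8]{GS}}]\label{tMS}
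Let $F$ be a field of characteristic zero.

{\rm(i) (Weil reciprocity)} If $F$ is algebraically closed and $\xi\in K_{q+1}(F(t))$, the residues of $\xi$ at the points of $\mathbb P^1(F)$ have sum zero in $K_q(F)$.

{\rm(ii) (Merkurjev and Suslin)} If $\mu_p\subset F$, the norm residue map $K_2(F)/p\to\operatorname{Br}(F)$ is injective.
\end{theorem}

\begin{theorem}[Bloch and Kato {\cite[\S\S4, 5]{BK}}]\label{tBK}
Let $F$ be a complete discretely valued field of characteristic zero containing $\mu_p$, with uniformizer $\pi$ and residue field $\kappa$ of characteristic $p$. Put $e=1/v(\pi)$ and $e'=pe/(p-1)$. For $m\ge1$ let $U^m\subset K_2(F)$ be generated by the symbols $\{1+\pi^mx,y\}$ with $x\in O_F$, $y\in F^\times$.

{\rm(i)} $\{1+\pi^mO_F,1+\pi^nO_F\}\subset U^{m+n}$.

{\rm(ii)} There is a surjective homomorphism $\rho_m:\Omega^1_\kappa\oplus\kappa\to U^m/U^{m+1}$ with
\[
\rho_m(\bar x\dlog\bar y,0)=\{1+\pi^mx,y\},\qquad\rho_m(0,\bar x)=\{1+\pi^mx,\pi\}.
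\]

{\rm(iii)} Let $0<m<e'$, and compose $\rho_m$ with the map to $K_2(F)/(U^{m+1}+pK_2(F))$. If $p\nmid m$, the composite is injective on $\Omega^1_\kappa$. If $p\mid m$, its kernel consists of the pairs $(\alpha,x)$ with $d\alpha=0$ and $x\in\kappa^p$.
\end{theorem}

\begin{theorem}[{\cite[Part I, 5.4]{GMS}}]\label{tV}
Let $X$ be the quotient by $G$ of the open subset of the regular representation on which $G$ acts freely. If $F$ is an infinite field, every $G$-torsor over $F$ is the fibre of the natural torsor on $X$ at a Zariski dense set of $F$-points.
\end{theorem}

\begin{theorem}[Bogomolov {\cite[\S5]{Bo}}; see also \cite{Pe}]\label{tBo}
Let $b:\bigwedge^2\F_p^d\to\F_p^r$ be surjective, and let $R$ be the span of its $r$ components. Then $B_0(G_b)\simeq R'/R$, where $R'$ is the space of alternating forms which vanish on all pairs $(x,y)$ with $b(x,y)=0$.
\end{theorem}

\section{The size of a Kummer tuple}

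Fix a finite group $G$ and a surjection $\varphi:G\to V=\F_p^d$. Let $E$ be a finite extension of the completed maximal unramified extension of $\mathbb Q_p$, containing as many roots of unity as we need for $G$. Fix a primitive $p$-th root of unity $\zeta\in E$. We write $\pi$ for a uniformizer of $E$, and $\varpi_s$ for an element of $E$ of valuation $s$.

A complete discretely valued extension $F$ of $E$ is \emph{admissible} if $\pi$ is a uniformizer of $F$ and its residue field $\kappa_F$ is finitely generated over $\Fb_p$. Let $T_F$ be the module of $O_E$-linear derivations $O_F\to O_F$. If $x_1,\dots,x_n$ lift a separating transcendence basis of $\kappa_F$, then $F$ is unramified over the completion of $E(x_1,\dots,x_n)$ for the Gauss valuation. Hence $T_F$ is free with basis $\partial/\partial x_i$. For $\eta\in\Omega^q_{F/E}$ define
\[
v_F(\eta)=\min\{v(\eta(D_1,\dots,D_q)):D_1,\dots,D_q\in T_F\}.
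\]
We have $v_F(\eta\wedge\eta')\ge v_F(\eta)+v_F(\eta')$. Also $v_F(\dlog x)\ge0$ for all $x\in F^\times$, because $x$ is a unit times a power of $\pi$.

For $a=(a_1,\dots,a_d)\in(F^\times)^d$ put
\[
\theta_a(D)=(Da_1/a_1,\dots,Da_d/a_d),\qquad M(a)=\theta_a(T_F)+pO_F^d\ \subset O_F^d .
\]
The lattice $M(a)$ depends only on the $a_i$ modulo $p$-th powers. There is a basis $e_1,\dots,e_d$ of $O_F^d$ such that
\begin{equation}\label{eSmith}
M(a)=\bigoplus_iO_F\,\varpi_{s_i}e_i,\qquad0\le s_1\le\dots\le s_d\le1 .
\end{equation}
The \emph{size} of $a$ is
\[
\ell(a)=\ell_F(a)=\sum_i(1-s_i).
\]
It is the length of $M(a)/pO_F^d$, normalized so that $O_F/p$ has length $1$.

To \emph{enlarge $E$} means to replace $E$ by a finite extension $E'$ and $F$ by $F\otimes_EE'$. This is an admissible field over $E'$ with the same residue field. Neither this operation nor a finite unramified extension of $F$ changes $v_F(\eta)$ or the $s_i$.

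Call $L/F$ a \emph{step} if both fields are admissible and $[L:F]=[\kappa_L:\kappa_F]=p$. Then $O_L=O_F[z]$ for some $z$. Derivations of $F$ extend uniquely to $L$, and
\begin{equation}\label{eT}
T_L=\{D\in T_F\otimes O_L:Dz\in O_L\}.
\end{equation}

\begin{lemma}\label{lTr}
Let $F$ be admissible.

{\rm(i)} After enlarging $E$ and making a finite unramified extension of $F$, a given finite \'etale $F$-algebra becomes a product of fields, each obtained from $F$ by a sequence of steps.

{\rm(ii)} If $L/F$ is finite and $L$ is admissible, then $v_F(\Tr_{L/F}\eta)\ge v_L(\eta)$ for all $\eta\in\Omega^q_{L/E}=\Omega^q_{F/E}\otimes_FL$.

{\rm(iii)} If $L/F$ is a step, then $\ell_L(a)\ge\ell_F(a)-1$.
\end{lemma}

\begin{proof}
(i) Apply Theorem \ref{tEpp} to a Galois splitting field, and replace $F$ by the maximal unramified subextension. The splitting field now has ramification index $1$ and purely inseparable residue extension. So its Galois group is a $p$-group, and (i) follows.

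(ii) By (i) we may assume that $L/F$ is a step. Let $f$ be the minimal polynomial of $z$, and choose $\gamma\in E$ with $v(\gamma)=v(f'(z))$. Euler's formula for the different gives
\begin{equation}\label{eEuler}
\Tr_{L/F}(\gamma^{-1}O_L)\subset O_F .
\end{equation}
Differentiating $f(z)=0$, we see that $Dz\in\gamma^{-1}O_L$ for $D\in T_F\otimes O_L$. By \eqref{eT}, the quotient $(T_F\otimes O_L)/T_L$ is cyclic and killed by $\gamma$. Thus $T_F\otimes O_L$ has a basis $D_1,\dots,D_n$ with $\gamma D_1,D_2,\dots,D_n\in T_L$. As $\eta$ is alternating, its values on $T_F$ have valuation at least $v_L(\eta)-v(\gamma)$. Now use \eqref{eEuler}.

(iii) By \eqref{eEuler}, $p/\gamma\in O_F$. So the lattice $M(a)$ formed over $L$ has cyclic quotient killed by $p$ in $M(a)\otimes O_L$.
\end{proof}

\begin{lemma}\label{lRep}
Let $x\in F^\times$ and $\sigma\in v(E^\times)\cap[0,1]$, with $v_F(\dlog x)\ge\sigma$. After enlarging $E$, we can write $x=y^px'$ with $x'$ a unit and $v(x'-1)\ge\sigma$.
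\end{lemma}

\begin{proof}
We will adjoin $\pi^{1/p}$ to $E$, so we may assume that $x$ is a unit and $\sigma>0$. Put $m=\sigma/v(\pi)$. Then $\pi^m$ divides both $p$ and $dx$. Since $d\bar x=0$, we have $x=y_0^p+\pi x_1$ in $O_F$, and $\pi^{m-1}$ divides $dx_1$. Repeating this gives $x\equiv\sum_{j<m}\pi^jy_j^p\pmod{\pi^m}$. Take $y=\sum_{j<m}\pi^{j/p}y_j$.
\end{proof}

\section{Rational families}

Over any extension $F$ of $E$, a tuple $a\in(F^\times)^d$ defines a homomorphism $\Gamma_F\to\mu_p^d\simeq V$ by Kummer theory. A \emph{lift} of $a$ is a continuous homomorphism $\rho:\Gamma_F\to G$ for which $\varphi\circ\rho$ is this homomorphism.

A tuple $a$ over an admissible field is \emph{marked} if there are a lift $\rho$ of $a$ and an element $g\in G$ such that
\begin{itemize}
\item $g$ commutes with the image of $\rho$, and $\varphi(g)\neq0$;
\item $M(a)$ contains a vector of $\Z^d$ which reduces to $\varphi(g)$.
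\end{itemize}
Let $m(G)$ be the supremum of the sizes of marked tuples, over all admissible fields and all enlargements of $E$.

\begin{lemma}\label{lLine}
Let $F$ be admissible. Consider a $G$-torsor over an open subset of $\mathbb P^1_F$ containing $0$ and $\infty$. If its fibre at $\infty$ is trivial and its fibre at $0$ is a lift of $a$, then $\ell(a)\le m(G)$.
\end{lemma}

\begin{proof}
Step 1. The generic fibre $\rho:\Gamma_{F(t)}\to G$ is a lift of a tuple $(f_1,\dots,f_d)$. We may take the $f_i$ to be polynomials in $t$ whose roots have multiplicity less than $p$. The hypothesis at $\infty$ allows us to take them monic. The hypothesis at $0$ shows that $f_i(0)\ne0$, and we may assume that $a_i=f_i(0)$. By Theorem \ref{tEpp}, enlarge $E$ so that a splitting field of $f_1\cdots f_d$ is admissible.

Step 2. Let $x$ be a root of $f_1\cdots f_d$, and put $L=F(x)$. Let $u_i(t-x)^{n_i}$ be the leading term of $f_i$ at $x$. The vector $n=(n_1,\dots,n_d)$ is non-zero modulo $p$. Let $L'$ be the completion of $L(y)$ for the Gauss valuation, and put
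\[
a'=(u_1y^{n_1},\dots,u_dy^{n_d})\in(L'^\times)^d .
\]
Using $y\,\partial/\partial y$ and the derivations of $L$, we see that $M(a')$ contains $n$ and $\theta_u(T_L)$.

We claim that $a'$ is marked. Put $N=|G|$. Since $\mu_N\subset L$ and $\operatorname{char}L=0$, the restriction of $\rho$ to the Galois group of $L((t-x))$ factors through $\mu_N\times\Gamma_L$, where the first coordinate is the Kummer character of $t-x$. Map $\Gamma_{L'}$ to $\mu_N\times\Gamma_L$ by the Kummer character of $y$ and by restriction. The composite $\Gamma_{L'}\to G$ is a lift of $a'$. Its image commutes with the image $g$ of a generator of $\mu_N$, and $\varphi(g)=n\bmod p$ for a suitable generator. This proves the claim, so $\ell(a')\le m(G)$.

Step 3. Let $I=\{i_1,\dots,i_q\}$ be a non-empty set of indices. Let $\eta_x\in\Omega^{q-1}_{L/E}$ be the $\dlog$ of the residue of $\{f_{i_1},\dots,f_{i_q}\}$ at $x$. Explicitly,
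\[
\eta_x=\pm\sum_{j=1}^q(-1)^jn_{i_j}\bigwedge_{h\ne j}\dlog u_{i_h}.
\]
Thus $\eta_x(D_2,\dots,D_q)$ is, up to sign, a $q\times q$ minor of the matrix with columns $n,\theta_u(D_2),\dots,\theta_u(D_q)$. These columns lie in $M(a')$. By \eqref{eSmith} for $a'$,
\begin{equation}\label{eRes}
v_L(\eta_x)\ge q-\ell(a')\ge q-m(G).
\end{equation}

Apply Theorem \ref{tMS}(i) to $\{t,f_{i_1},\dots,f_{i_q}\}$ over the algebraic closure of $F$, and take $\dlog$. The point $\infty$ contributes nothing, because the $f_i$ are monic. Collecting conjugate roots, we get
\[
\dlog a_{i_1}\wedge\dots\wedge\dlog a_{i_q}=\sum_x\pm\Tr_{F(x)/F}(\dlog x\wedge\eta_x).
\]
By \eqref{eRes} and Lemma \ref{lTr}(ii), the left side has valuation at least $q-m(G)$.

Finally let $q$ be the number of exponents $s_i<1$ of $M(a)$; we may assume $q>0$. These exponents are also the first $q$ exponents of the module $\theta_a(T_F)$. So for some $I$ the left side has valuation $s_1+\dots+s_q=q-\ell(a)$. Hence $\ell(a)\le m(G)$.
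\end{proof}

\begin{prop}\label{pMax}
Let $a$ be a tuple over an admissible field $F$ which has a lift to $G$, and let $\operatorname{char}K=0$.

{\rm(i)} If $K(G)$ is retract rational over $K$, then $\ell(a)\le m(G)$.

{\rm(ii)} If $K(G)$ has an extension of degree $n$ which is rational over $K$, then $\ell(a)\le m(G)+v(n)$.
\end{prop}

\begin{proof}
Take $X$ as in Theorem \ref{tV}. There are a dense open subset $X_0\subset X_K$, an open subset $Y$ of an affine space, and a morphism $Y\to X_0$ which has a section in case (i) and is finite \'etale of degree $n$ in case (ii). These data are defined over a finitely generated field. Such a field embeds in a finite extension of $E$, so we may assume $K=E$.

By Theorem \ref{tV}, a lift of $a$ is the fibre at a point of $X_0(F)$. In case (i) this point comes from some $y_0\in Y(L)$ with $L=F$. In case (ii), apply Lemma \ref{lTr}(i) to the fibre of $Y$ over the point. The factors have $p$-power degrees with sum $n$, so the smallest degree divides $n$. We obtain $y_0\in Y(L)$, where $L$ is reached from $F$ in at most $v(n)$ steps.

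After enlarging $E$, there is a point $y_\infty\in Y(E)$ over which the torsor pulled back from $X_0$ is trivial. Pull this torsor back along $t\mapsto y_\infty+(y_0-y_\infty)/(1+t)$. Lemma \ref{lLine} gives $\ell_L(a)\le m(G)$, and Lemma \ref{lTr}(iii) finishes the proof.
\end{proof}

\section{The commutator relations}

In this section $G$ is a $p$-group of class two with center $Z$, the quotient $V=G/Z$ is elementary abelian, and $\varphi$ is the projection. Let $R$ be the space of alternating forms $\psi\circ[\ ,\ ]$ on $V$, where $\psi\in\operatorname{Hom}([G,G],\F_p)$. We represent each $\omega\in R$ by a skew-symmetric integer matrix $(\omega_{ij})$.

\begin{lemma}\label{lLift}
A tuple $a\in(F^\times)^d$ has a lift to $G$ if and only if $\sum_{i<j}\omega_{ij}\{a_i,a_j\}\in pK_2(F)$ for every $\omega\in R$.
\end{lemma}

\begin{proof}
The obstruction is the image in $H^2(F,Z)$ of the class of the extension $G$. Since $Z$ is a product of groups $\mu_n\subset F^\times$, it vanishes if and only if it dies in $\operatorname{Br}(F)$ under each character of $Z$. A class in $H^2(V,\mu_\infty)$ is determined by its commutator form. So the classes given by these characters are those of the cocycles $\zeta^{\sum_{i<j}\omega_{ij}x_iy_j}$ with $\omega\in R$. As $E$ contains enough roots of unity, their images in $\operatorname{Br}(F)$ are, up to sign, the images of $\sum_{i<j}\omega_{ij}\{a_i,a_j\}$. Apply Theorem \ref{tMS}(ii).
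\end{proof}

The $\dlog$ of an element of $pK_2(F)$ is divisible by $p$. We need a little more.

\begin{lemma}\label{lK2}
Let $F$ be admissible, and use the notation of Theorem \ref{tBK}. If $1\le m\le e'$ and $\xi\in U^m\cap pK_2(F)$, then $v_F(\dlog\xi)\ge1+m/(pe)$.
\end{lemma}

\begin{proof}
The $\dlog$ of any element of $U^j$ has valuation at least $j/e$. This settles the case $m=e'$, since $e'/e=1+e'/(pe)$. For $m<e'$ we use descending induction. It suffices to show that
\begin{equation}\label{eInd}
\xi\in pU^{\lceil m/p\rceil}+U^{m+1}.
\end{equation}
For a unit $x$, the Steinberg relation gives
\begin{equation}\label{eSt}
\{1+\pi^mx,-x\}=-m\{1+\pi^mx,\pi\},
\end{equation}
and the left side represents $\rho_m(d\bar x,0)$.

If $p\nmid m$, then \eqref{eSt} shows that $\rho_m$ maps $\Omega^1_\kappa$ onto $U^m/U^{m+1}$. By Theorem \ref{tBK}(iii), $\xi\in U^{m+1}$.

Suppose that $p\mid m$. By Cartier's theorem, a closed $1$-form is a sum of forms $d\bar x$ and $\bar x^p\dlog\bar y$. By Theorem \ref{tBK}(iii), $\xi$ is therefore congruent modulo $U^{m+1}$ to a sum of symbols \eqref{eSt} and symbols $\{1+\pi^mx^p,y\}$ with $x\in O_F$, $y\in F^\times$. The former lie in $pU^m$. For the latter, the inequality $e+m/p>m$ gives
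\[
\{1+\pi^mx^p,y\}\equiv p\{1+\pi^{m/p}x,y\}\pmod{U^{m+1}}.
\]
This proves \eqref{eInd}.
\end{proof}

The lemma sees only the smallest exponent $s_1$ of a tuple. To reach the others, we pass to an extension in which the large differentials have been made smaller.

\begin{prop}\label{pOrth}
Let $a$ be a tuple over an admissible field $F$ which has a lift to $G$, and let $e_i$, $s_i$ be as in \eqref{eSmith}. If
\[
s_i\le s_j<1-(1-2/p)s_i ,
\]
then $\omega(\bar e_i,\bar e_j)=0$ for every $\omega\in R$.
\end{prop}

\begin{proof}
Put $\sigma=s_i$. The hypothesis gives $\sigma<p/(2p-2)<1$.

Step 1. After enlarging $E$, there is a finite admissible extension $L/F$ with
\begin{equation}\label{eTrunc}
T_L=\{D\in T_F\otimes O_L:\theta_a(D)\in\varpi_\sigma O_L^d\}.
\end{equation}
We impose the $d$ conditions one at a time. Consider the coordinate $a_h$, and put $s=v_F(\dlog a_h)$. If $s\ge\sigma$, there is nothing to do. Otherwise Lemma \ref{lRep} gives $a_h=y^p(1+\varpi_sx)$, where $x\in O_F$ and the second factor is a unit. Since $s<1$, we have $v_F(dx)=0$, so $\bar x$ is not a $p$-th power. Adjoin a root $z$ of
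\[
z^p+\varpi_{\sigma-s}z=x .
\]
This is a step with ring of integers $O_F[z]$. We have $(pz^{p-1}+\varpi_{\sigma-s})Dz=Dx$, and the factor on the left has valuation $\sigma-s$. So the condition in \eqref{eT} reads $v(Dx)\ge\sigma-s$, which is equivalent to $v(Da_h/a_h)\ge\sigma$. Repeat this over the new field with the next coordinate. After $d$ stages we have \eqref{eTrunc}.

Step 2. By \eqref{eTrunc}, $v_L(\dlog a_h)\ge\sigma$ for all $h$. Use Lemma \ref{lRep} over $L$ to change $a$ by $p$-th powers into a tuple $a'$ of units congruent to $1$ modulo $\varpi_\sigma$. Put $\xi=\sum_{h<k}\omega_{hk}\{a'_h,a'_k\}$. By Lemma \ref{lLift}, $\xi\in pK_2(L)$. If $\sigma>0$, then also $\xi\in U^{2\sigma e}$ by Theorem \ref{tBK}(i), and Lemma \ref{lK2} applies. In either case $v_L(\dlog\xi)\ge1+2\sigma/p$. In other words,
\begin{equation}\label{eIso}
v\bigl(\omega(\theta_{a'}(D),\theta_{a'}(D'))\bigr)\ge1+2\sigma/p\qquad(D,D'\in T_L).
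\end{equation}

Step 3. Choose $D,D'\in T_F$ with $\theta_a(D)\equiv\varpi_{s_i}e_i$ and $\theta_a(D')\equiv\varpi_{s_j}e_j$ modulo $p$. They belong to $T_L$ by \eqref{eTrunc}, so the same congruences hold for $\theta_{a'}$. The error terms change the value of $\omega$ by an element of valuation at least $1+\sigma$. Hence \eqref{eIso} gives
\[
s_i+s_j+v(\omega(e_i,e_j))\ge1+2s_i/p .
\]
By hypothesis $s_i+s_j<1+2s_i/p$. Thus $v(\omega(e_i,e_j))>0$.
\end{proof}

\begin{prop}\label{pUp}
Let $U$ run through the isotropic subspaces of $\overline V$ which contain a non-zero vector of $V$. Then
\[
m(G)\le\frac\mu{2p-2},\qquad\text{where }\ \mu=\max_U\bigl(p\dim U+(p-2)\dim U^\perp\bigr).
\]
\end{prop}

\begin{proof}
Let $a$ be a marked tuple over $F$, with marking $g$. For $0<\sigma<1$, let $U_\sigma\subset\kappa_F^d$ be the span of the $\bar e_i$ with $s_i<\sigma$. It contains the reduction of $M(a)$, hence $\varphi(g)$.

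Put $\sigma_0=p/(2p-2)$ and $\sigma^*=1-(1-2/p)\sigma$. The map $\sigma\mapsto\sigma^*$ sends $(0,\sigma_0)$ onto $(\sigma_0,1)$. For $0<\sigma<\sigma_0$ we have $U_\sigma\subset U_{\sigma^*}$, and these two spaces commute by Proposition \ref{pOrth}. Commuting pairs of nested subspaces which have given dimensions and contain $\varphi(g)$ form a projective scheme over $\F_p$. It has a $\kappa_F$-point, so it has an $\Fb_p$-point. Therefore $p\dim U_\sigma+(p-2)\dim U_{\sigma^*}\le\mu$. It follows that
\[
\ell(a)=\int_0^1\dim U_\sigma\,d\sigma=\int_0^{\sigma_0}\Bigl(\dim U_\sigma+\frac{p-2}p\dim U_{\sigma^*}\Bigr)d\sigma\le\frac{\sigma_0\mu}p .\qedhere
\]
\end{proof}

\section{Extensions of large size}

Let $2\le c<p$, and let $P$ be a finite group of exponent $p$ and class at most $c$. Enlarge $E$ so that it contains an element $\varepsilon$ with $v(\varepsilon)=1/(c(p-1))$. The next lemma uses a collection process of the kind introduced by Jennings \cite{Je}.

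\begin{lemma}\label{lLat}
There is an $O_E$-lattice $\Lambda$ in $E[P]$ such that $(g-1)\Lambda\subset\varepsilon\Lambda$ for all $g\in P$.
\end{lemma}

\begin{proof}
Let $J$ be the augmentation ideal of $O_E[P]$, and put $\Lambda=\sum_{n\ge0}\varepsilon^{-n}J^n$. We must show that $\Lambda$ is bounded.

For $g\ne1$, let $w(g)\le c$ be the index of the last term of the lower central series containing $g$. Give the product $(g_1-1)\cdots(g_k-1)$ the weight $\sum w(g_i)$. Then $J^n$ is spanned by products of weight at least $n$. Fix an order on $P\setminus\{1\}$, and sort the factors by means of
\[
(g-1)(h-1)=(h-1)(g-1)+(ghg^{-1}h^{-1}-1)hg .
\]
Moving $hg$ to the right end conjugates the later factors and preserves their weights. So each exchange produces an extra term which is zero, or has fewer factors and no smaller weight. By induction, $J^n$ lies in the right ideal generated by the ordered products $\prod_{g\ne1}(g-1)^{\alpha_g}$ with $\sum\alpha_g\ge n/c$.

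Since $g^p=1$, we have $(g-1)^p\in p(g-1)\Z[g]$. Hence the coefficients of $(g-1)^\alpha$ have valuation at least $\alpha/(p-1)-1$. So the coefficients of any element of $J^n$ have valuation at least $nv(\varepsilon)-|P|$.
\end{proof}

\begin{prop}\label{pLow}
Let $\varphi=(\varphi_1,\dots,\varphi_d):P\to\F_p^d$ be surjective. There is a tuple $a$ over an admissible field which has a lift to $P$ and satisfies
\[
\ell(a)=\frac{d(p-c)}{c(p-1)} .
\]
\end{prop}

\begin{proof}
Put $\lambda=(\zeta-1)/\varepsilon$. Let $y_1,\dots,y_N$ be a basis of $\Lambda$, regarded as variables on which $P$ acts linearly. Let $P$ act on further variables $t_1,\dots,t_d$ by
\[
g(1+\lambda t_i)=\zeta^{\varphi_i(g)}(1+\lambda t_i).
\]
Then $gt_i-t_i\equiv\varepsilon\varphi_i(g)\pmod{\varepsilon\pi}$. Thus $P$ acts faithfully on $O_E[y,t]$, and trivially modulo $\varepsilon$. Let $L$ be the completion of $E(y,t)$ for the Gauss valuation, and put $F=L^P$. Both fields are admissible, and $(g-1)O_L\subset\varepsilon O_L$. The operator $(g-1)/\varepsilon$ therefore induces a derivation $\partial_g$ of $\kappa_L$. It vanishes on $\kappa_F$, and $\partial_g\bar t_i=\varphi_i(g)$.

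Define $a_i=(1+\lambda t_i)^p=1+\lambda^px_i\in F$. The extension $L/F$ gives a lift of $a$. Since $(p-1)v(\lambda)<1$, we have $x_i\in O_F$ and $\bar x_i=\bar t_i^{\,p}$. Choosing $g$ with $\varphi(g)$ the $i$-th unit vector, we see that $\bar t_i\notin\kappa_F(\bar t_j:j\ne i)$. So $\bar x_1,\dots,\bar x_d$ are $p$-independent in $\kappa_F$, and they belong to a separating transcendence basis.

Hence $\theta_a(T_F)=\lambda^pO_F^d$. As $v(\lambda^p)=p(c-1)/(c(p-1))<1$, we get $\ell(a)=d(1-v(\lambda^p))$, which is the stated value.
\end{proof}

\section{Proofs of Theorems \ref{tA}, \ref{tB} and \ref{tD}}

\begin{proof}[Proof of Theorem \ref{tB}]
Let $d=\dim V$, and let $b$ be the commutator map of $G$. Apply Proposition \ref{pLow} to $G_b$ with $c=2$. We get a tuple of size $d(p-2)/(2p-2)$ which lifts to $G_b$. The criterion of Lemma \ref{lLift} is the same for $G_b$ and $G$, so the tuple lifts to $G$. Propositions \ref{pMax} and \ref{pUp} give
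\begin{equation}\label{eMain}
(p-2)d\le p\dim U+(p-2)\dim U^\perp
\end{equation}
for some isotropic $U$ containing a non-zero vector of $V$. This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tA}]
For $p=2$ there is nothing to prove. Let $p$ be odd, and let $p^n$ be the exponent of the abelian group $V=G/Z$.

\medskip{\it Case 1.} $n\ge2$.

Let $A$ be the inverse image of $p^{n-1}V$. By bilinearity of the commutator, $p^{n-1}V$ commutes with the kernel of multiplication by $p^{n-1}$ on $V$. It also lies in that kernel. Hence $A$ is abelian and $|A:Z|\,|C_G(A):Z|\ge|V|$.

\medskip{\it Case 2.} $n=1$.

Take $U$ as in Theorem \ref{tB}, containing $x\in V\setminus\{0\}$. Put $d=\dim V$, $u=\dim U$ and $w=\dim U^\perp$. Since $u\le w$, inequality \eqref{eMain} gives $u+w\ge d(p-2)/(p-1)$.

If $d<p$, then in fact $u+w\ge d$. Otherwise $d-w\ge u+1$, and \eqref{eMain} gives $2u\ge p-2$. As $p$ is odd, $2u\ge p-1$, and so $d\ge2u+1\ge p$.

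It remains to replace $U$ by a subspace defined over $\F_p$. We use the measuring argument of Chermak and Delgado \cite{CD}. The subspaces $S\subset\overline V$ with $x\in S\subset x^\perp$ are closed under sum, intersection and $S\mapsto S^\perp$. The function $h(S)=\dim S+\dim S^\perp$ satisfies
\[
h(S+S')+h(S\cap S')\ge h(S)+h(S'),\qquad h(S^\perp)\ge h(S).
\]
So among these subspaces there is a smallest one $S_0$ at which $h$ is maximal, and $S_0\subset S_0^\perp$. By uniqueness $S_0$ is defined over $\F_p$. Also $h(S_0)\ge u+w$. Let $A$ be the inverse image of $S_0\cap V$ in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tD}]
Let $a$ be a marked tuple with marking $g$, and put $C=\varphi(C_G(g))$. The homomorphism defined by $a$ takes values in $C$. So $\prod a_i^{n_i}$ is a $p$-th power whenever the linear form $(n_i)$ vanishes on $C$. Hence $M(a)/pO_F^d\subset C\otimes O_F/p$, and $\ell(a)\le\dim C$. This shows that
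\[
m(G)\le\max_{\varphi(g)\ne0}\dim\varphi(C_G(g)).
\]
By Proposition \ref{pLow}, some tuple which lifts to $G$ has size at least $m(G)+\delta$. Apply Proposition \ref{pMax}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cE}]
Let $\varphi:G\to\F_p^d$ be the abelianization. The commutator map of the largest quotient of class two is the exterior product. So commuting elements of $G$ have linearly dependent images, and the maximum in Theorem \ref{tD} is $1$.
\end{proof}

\section{Proof of Theorem \ref{tC}}

Put $\nu=p/(p-2)$ and $\tau=3^rp^{2\nu-r}$. The hypothesis says that $\tau<1$. The maps $b$ are the $\F_p$-points of an affine space $\mathbb A^N$.

\medskip
Step 1. Call $b$ \emph{exceptional} if there are subspaces $U\subset W\subset\Fb_p^{\,d}$ with $b(U,W)=0$, such that
\[
u=\dim U\ge1,\qquad k=\codim W\le\nu u .
\]
If $b$ is not exceptional, then the center of $G_b$ is $\F_p^r$, and $K(G_b)$ is not retract rational by Theorem \ref{tB}. We show that exceptional maps are rare.

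Fix $u$ and $k$, and put $w=d-k$. Then $w\ge d/(1+\nu)$. The variety of flags $U\subset W$ is covered by at most $d^{u+k}$ affine spaces of dimension $f=u(w-u)+wk$. On each of them, after a permutation of the columns, $W$ is spanned by the rows $z_1,\dots,z_w$ of a matrix
\[
\begin{pmatrix}I_u&*&*\\0&I_{w-u}&*\end{pmatrix},
\]
and $U$ by the first $u$ rows. The condition $b(U,W)=0$ says that $b(z_i,z_j)=0$ for $i\le u$ and $i<j\le w$. These are $rn$ equations of degree at most $3$ on $\mathbb A^N\times\mathbb A^f$, where
\[
n=uw-u(u+1)/2\ \ge\ u(w-1)/2 .
\]
For each flag they are independent linear conditions on $b$. So they define an irreducible variety of dimension $N+f-rn$, whose degree is at most $3^{rn}$ by B\'ezout's inequality. The closure of its projection to $\mathbb A^N$ has no larger dimension or degree. Again by B\'ezout's inequality, an affine variety of dimension $j$ and degree $D$ has at most $Dp^j$ points over $\F_p$. (For degrees of affine varieties see \cite{He}.)

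From $k\le\nu u$ we get $f\le2\nu n+\nu u$. The proportion of maps which are exceptional for the given $u$ and $k$ is therefore at most
\[
d^{u+k}\,3^{rn}p^{f-rn}\le\bigl(d^{1+\nu}p^\nu\tau^{(w-1)/2}\bigr)^u .
\]
The expression in parentheses tends to $0$ exponentially in $d$, uniformly in $u$ and $k$. There are at most $d^2$ pairs $(u,k)$. So the proportion of exceptional maps tends to $0$.

\medskip
Step 2. An alternating form of rank at most $2r+2$ is a sum of $r+1$ decomposable forms, so there are at most $p^{(2r+2)d}$ such forms. Hence, for a proportion of the maps $b$ tending to $1$, every non-trivial linear combination of the components of $b$ has rank greater than $2r+2$. We show that $B_0(G_b)=0$ for such $b$, using Theorem \ref{tBo}.

Let $S$ be a space of alternating forms on $\F_p^d$. By orthogonality of characters, the number of pairs $(x,y)$ on which all forms of $S$ vanish is
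\[
\frac{p^{2d}}{|S|}\,\Sigma(S),\qquad\text{where }\ \Sigma(S)=\sum_{\omega\in S}p^{-\rank\omega}.
\]
Suppose that $R'\ne R$, and choose $R\subset S\subset R'$ with $\dim S=r+1$. The spaces $R$ and $S$ vanish on the same pairs, so $\Sigma(S)=p\Sigma(R)\ge p$. On the other hand, every plane in $S$ meets $R$. So the forms in $S$ of rank at most $r+1$ lie on a single line, and
\[
\Sigma(S)\le1+(p-1)p^{-2}+p^{r+1}p^{-r-2}<2 .
\]
This contradiction shows that $B_0(G_b)=0$, and Theorem \ref{tC} is proved. \qed

\end{document}
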